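\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ga}{\mathrm{Gal}}
\newcommand{\Ram}{\mathrm{Ram}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\numberwithin{equation}{section}

\begin{document}

\title[Short geodesics and commensurability]{Short closed geodesics and the
commensurability of arithmetic locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The aim of this paper is to determine how much of the length spectrum is
needed in the rigidity theorems of Prasad and Rapinchuk \cite{PR}. Those
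theorems compare all the semi-simple elements of two arithmetic lattices, or
all the closed geodesics of two locally symmetric spaces. We show that for
spaces of volume at most $V$ it is enough to look at lengths up to $C\log V$,
where $C$ depends only on the universal cover, and that the order $\log V$ is
best possible. This holds for every irreducible symmetric space of noncompact
type. The quotients need not be compact or congruence, and their trace fields
are arbitrary.

We first fix the setting. Let $\F$ be $\R$ or $\C$, and let $G$ be a connected
adjoint absolutely simple $\F$-group with $G(\F)$ noncompact. Let $\fX$ be the
symmetric space of $\cG=G(\F)^\circ$, with the Killing metric. The letters
$\Gamma,\Gamma_1,\Gamma_2$ will denote torsion-free arithmetic lattices in
$\cG$. Such a $\Gamma$ has a trace field $K$, dense in $\F$, and an associated
$K$-form $H$ of $G$, compact at all the other archimedean places. It is a
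subgroup of $H(K)$ commensurable with $H(\cO_K)$. Let $\Delta$ be the Dynkin
diagram of $H$ with its $*$-action of the Galois group. For a place $v$, let
$\Delta^v\subset\Delta$ be the set of distinguished vertices in the Tits index
of $H/K_v$. For semi-simple $\gamma\in\Gamma$, let $\lambda(\gamma)$ be its
translation length, and let $E(\gamma)\subset\C^\times$ be the group generated
by the eigenvalues of $\mathrm{Ad}\,\gamma$.

\medskip
\noindent{\bf Definitions. 1.} (\cite{PR}) Semi-simple elements
$\gamma_1,\gamma_2$ are \emph{weakly commensurable} if
$E(\gamma_1)\cap E(\gamma_2)\neq\{1\}$.

{\bf 2.} The lattices $\Gamma_1,\Gamma_2$ have the \emph{same local type} if,
possibly after replacing $\Gamma_2$ by its complex conjugate when $\F=\C$, we
have $K_1=K_2$ and there is a Galois-equivariant isomorphism
$\varphi\colon\Delta_1\to\Delta_2$ with $\varphi(\Delta_1^v)=\Delta_2^v$ for
all places $v$.

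\begin{main}\label{A}
There is a constant $C=C(\fX)$ with the following property. If
$\Gamma_1,\Gamma_2$ have covolume at most $V$ and do not have the same local
type, then one of them contains a semi-simple element $\gamma\ne1$ with
$\lambda(\gamma)\le C\log V$ that is not weakly commensurable to any
semi-simple element of the other.
\end{main}

The next theorem lists what the local type determines. It is essentially
contained in \cite{PR,PR2,PR3,Gar}. We include a proof because our hypothesis
is phrased differently. Put $M_i=\Gamma_i\backslash\fX$, and let $L(M_i)$ be
the set of lengths of closed geodesics of $M_i$, iterates included. We call
the types $A_n$ $(n>1)$, $D_{2n+1}$ and $E_6$ \emph{exceptional}.

\begin{main}\label{B}
Suppose that $\Gamma_1,\Gamma_2$ have the same local type.
\begin{enumerate}
\item[(i)] The Tits indices of $H_1$ and $H_2$ over the trace field are
isomorphic, and $M_1$ is compact if and only if $M_2$ is. Given $M_1$, there
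are finitely many possibilities for the commensurability class of $M_2$.
\item[(ii)] If $G$ is not of exceptional type, $M_1$ and $M_2$ are
commensurable.
\item[(iii)] If the trace field is neither $\Q$ nor imaginary quadratic, then
$\Q\cdot L(M_1)=\Q\cdot L(M_2)$.
\end{enumerate}
\end{main}

Together, these two statements are an effective form of Theorems B--E of
\cite{PR} for arithmetic lattices in $\cG$. We turn to geometry. Reid \cite{Re}
and Chinburg, Hamilton, Long and Reid \cite{CHLR} showed that the length set
determines the commensurability class of an arithmetic hyperbolic $2$- or
$3$-manifold. For $\F=\R$ and the non-exceptional types this was proved in
\cite{PR}, with \cite{PR2} and \cite{Gar} supplying type $D_{2n}$. In rank
$>1$ that proof assumes Schanuel's conjecture. The closest effective result is
due to Linowitz, McReynolds, Pollack and Thompson
\cite[Theorem 1.1]{LMPT}, and concerns type $A_1$. For compact arithmetic
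surfaces it requires the lengths up to $c_1\exp(c_2V^{130}\log V)$. For
$3$-manifolds it requires the complex lengths up to
$c_3\exp((\log V)^{\log V})$. Our main result is the following.

\begin{main}\label{C}
For every $A\ge0$ there is a constant $C=C(\fX,A)$ with the following
property. Let $M_1,M_2$ have volume at most $V$. Suppose that for $i=1,2$ and
each $\lambda\in L(M_i)$ with $\lambda\le C\log V$ there is a positive integer
$m\le V^A$ with $m\lambda\in L(M_{3-i})$. Then $\Gamma_1,\Gamma_2$ have the
same local type. In particular, $M_1$ and $M_2$ are commensurable unless $G$
is of exceptional type.

If $\fX$ has rank one, or if Schanuel's conjecture holds, the bound on $m$ can
be omitted.
\end{main}

The case $A=0$ covers spaces whose length sets agree up to $C\log V$. It is
unconditional in all ranks. (A proof of Schanuel's conjecture has recently
been announced; see the report in \cite[Remark 1]{La}. We do not use it.) The
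theorem extends at once to lattices in the full isometry group, since
intersecting with $\cG$ changes volumes and lengths by bounded factors, which
are absorbed by $A$. For every $\fX$, the bound $C\log V$ in Theorems \ref{A}
and \ref{C} is optimal up to the value of $C$ (Proposition \ref{sharp}). The
exceptional types cannot be included in the commensurability statement, by
\cite[\S9]{PR}.

In rank one we also obtain a finite and stable version of the isospectrality
theorem \cite[Theorem 10.4]{PR}. Let $\mu_1(M)\le\mu_2(M)\le\cdots$ be the
Laplace eigenvalues of $M$.

\begin{main}\label{D}
Let $\fX$ have rank one. There is $C=C(\fX)$ with the following property. Let
$M_1,M_2$ be compact of volume at most $V$, and let $d$ be the larger of the
degrees of their trace fields. Put $J=V^{Cd}$, or $J=V^{Cd^3}$ if $\fX$ is
hyperbolic $3$-space. If $|\mu_j(M_1)-\mu_j(M_2)|\le J^{-2}$ for all $j\le J$,
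then $\Gamma_1,\Gamma_2$ have the same local type.
\end{main}

Here $d=O(\log V)$. We do not claim that Theorem \ref{D} is sharp, and we have
no analogue of it in higher rank. We also leave open the case where only one
of the two lattices is assumed arithmetic. Arithmeticity cannot be dropped for
both: Futer and Millichap \cite{FM} construct incommensurable hyperbolic
$3$-manifolds of volume about $n$ whose lengths agree up to $n$.

As in \cite{PR}, the proofs rest on generic elements with prescribed local
behaviour. The difficulty is to find \emph{short} ones in a lattice that may
have a poor spectral gap. We find short elements in a congruence overgroup,
chosen so that the quotient of any two of them has the required behaviour, and
then apply the pigeonhole principle (\S3). In higher rank, Schanuel's
conjecture is replaced by point counting and Ax's theorem, following the
strategy of Pila and Zannier \cite{PZ}. Since the degree of $K$ is unbounded,
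we need the counting theorem of Binyamini, Novikov and Zak \cite{BNZ}.

\medskip
\noindent{\it Notations and conventions.} We always take $V\ge2$. The letters
$c,C$ denote positive constants that depend only on $\fX$ and on constants
chosen earlier. A quantity is \emph{bounded} if it is at most $C$, and
\emph{moderate} if it lies between $V^{-C}$ and $V^C$. We write $\Phi$, $W$,
$r$ for the absolute root system, Weyl group and rank of $G$, and put
$\omega=|\mathrm{Aut}\,\Phi|$. Number fields lie in $\overline\Q\subset\C$. For
such a field $k$, $D_k$ is the absolute value of its discriminant and
$\Ga_k=\Ga(\overline\Q/k)$. A superscript $c$ denotes complex conjugation. For
a torus $T$, $X(T)$ is its character group and $K_T$ its splitting field. For
regular semi-simple $g$, $T_g$ is the maximal torus containing $g$. References
to \cite{PR} use the numbering of the arXiv version.

\section{Preliminaries}

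Let $\Gamma$ have covolume at most $V$. Let $L$ be the smallest Galois
extension of $K$ over which $H$ is an inner form. Let $\Ram(H)$ be the set of
finite places where $H$ is not quasi-split, and let $q_v$ be the norm of $v$.
It follows from Prasad's volume formula and the work of Borel and Prasad that
\begin{equation}\label{vol}
D_L\le V^C,\qquad \prod_{v\in\Ram(H)}q_v\le V^C,\qquad [K:\Q]\le C\log V .
\end{equation}
See \cite[\S\S3.3, 4.1, 4.3]{Be} for $r\ge2$, and \cite[\S3]{BGLS} and
\cite{LMPT} for type $A_1$.

\medskip
\noindent{\bf Eigenvalues and lengths.} Let $\gamma\in\Gamma$ be semi-simple
and let $T$ be a maximal $K$-torus containing it. Then
$E(\gamma)=\{\chi(\gamma):\chi\in X(T)\}$. This group consists of units of
$K_T$, and $[K_T:K]\le\omega$. As $H$ is compact at the other archimedean
places, for $a\in E(\gamma)$ and $\tau\in\Ga_\Q$ we have
\begin{equation}\label{unit}
|\tau a|=1\quad\text{unless $\tau|_K$ is the identity or complex conjugation.}
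\end{equation}

Let $\ell(\gamma)$ be the Lyapunov projection of $\gamma$ to the closed Weyl
chamber, and let $\beta_1,\dots,\beta_l$ be the simple restricted roots. Put
$u_j(\gamma)=2\beta_j(\ell(\gamma))$ and $u=(u_1,\dots,u_l)$. By
\cite[Proposition 8.2]{PR}, $L(\Gamma\backslash\fX)$ consists of the numbers
$\lambda(\gamma)$ with $\gamma\neq1$ semi-simple, and
$\lambda(\gamma)^2=Q(u(\gamma))$ for a fixed positive definite rational
quadratic form $Q$. Each $e^{u_j(\gamma)}$ equals $|\alpha(\gamma)|^2$ for a
root $\alpha$. So these numbers lie in $K_TK_T^c$, which is $K_T$ if $\F=\R$.
By (\ref{unit}) their logarithmic Weil heights satisfy
\begin{equation}\label{ht}
h(e^{u_j(\gamma)})\le C\lambda(\gamma)/[K:\Q].
\end{equation}

Put $\nu(a)=a$ if $\F=\R$, and $\nu(a)=aa^c$ if $\F=\C$. Then
$e^{u_j(\gamma)}\in\nu(E(\gamma))$. We call $\gamma$ \emph{$\R$-regular} if all
$u_j(\gamma)>0$; in rank one this just means $\gamma\ne1$. In that case $T$
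contains a maximal $\F$-split torus, and
\begin{equation}\label{indep}
e^{u_j(\gamma)}=\nu(\chi_j(\gamma))\quad\text{with linearly independent }
\chi_1,\dots,\chi_l\in X(T).
\end{equation}
Indeed, choose roots $\alpha_j$ restricting to the $\beta_j$, and take
$\chi_j=\alpha_j+\alpha_j^c$ if $\F=\R$ and $\chi_j=\alpha_j$ if $\F=\C$.

\medskip
\noindent{\bf Mixing.} Call a lattice $\Lambda\subset\cG$ \emph{expanding} if
$l\ge2$, or if it contains the image of a congruence subgroup of
$\widetilde H(K)$ for some pair $(K,H)$ as above, where $\widetilde H$ is the
simply connected cover. The representations $L^2_0(\Lambda\backslash\cG)$, with
$\Lambda$ expanding, are uniformly isolated from the trivial one. For $l\ge2$
this is property (T). For congruence lattices it is property $(\tau)$
\cite{BuS,Cl}; see \cite{Le} for the uniformity in $K$ and $H$. Hence
\cite[\S3]{KM} there are $\kappa>0$ and a Sobolev norm $\mathcal S$, depending
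only on $\cG$, such that for expanding $\Lambda$, real smooth compactly
supported $f_1,f_2$ on $\Lambda\backslash\cG$, and $a\in\cG$,
\begin{equation}\label{mix}
\Big|\int f_1(x)f_2(xa)\,dx-\frac{\int f_1\int f_2}{\mathrm{covol}\,\Lambda}\Big|
\le Ce^{-\kappa\, d(o,ao)}\mathcal S(f_1)\mathcal S(f_2).
\end{equation}
Here $o\in\fX$ is a base point. Let $B_\eta$ be the $\eta$-ball about $1$ in
$\cG$ for a left-invariant Riemannian metric. By the Kazhdan--Margulis theorem
\cite[Ch.~XI]{Ra}, there is $\eta_0\in(0,1/2)$ such that every lattice has a
conjugate meeting $B_{2\eta_0}$ trivially. We say that such a conjugate is
\emph{in good position}. In particular, covolumes are at least $c$.

\begin{lemma}\label{short}
Let $\Lambda$ be in good position, and let $\Lambda'\subset\Lambda$ be
expanding of covolume at most $N$, where $N\ge2$. If $\eta\le\eta_0$ and
$d(o,ao)\ge C\log(N/\eta)$, then every coset $\Lambda'g$ with $g\in\Lambda$
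meets $B_\eta aB_\eta$.
\end{lemma}

\begin{proof}
The maps $b\mapsto\Lambda'b$ and $b\mapsto\Lambda'gb$ are injective on
$B_\eta$. Push forward along them a nonnegative bump function of integral $1$.
This gives $f_1,f_2$ with $\mathcal S(f_i)\le\eta^{-C}$. By (\ref{mix}),
$\int f_1(x)f_2(xa)\,dx>0$. Thus $\Lambda'ba=\Lambda'gb'$ for some
$b,b'\in B_\eta$.
\end{proof}

We also need a crude substitute for the effective Chebotarev theorem.

\begin{lemma}\label{prime}
Let $\Sigma$ be a finite set of primes of a number field $F$. There is a prime
$\mathfrak p\notin\Sigma$ of residue degree one with
$\log N\mathfrak p\le C(\log 2D_F+|\Sigma|)$.
\end{lemma}

\begin{proof}
Let $n=[F:\Q]$ and $x=t^n\ge2\sqrt{D_F}$. By Minkowski's counting argument, at
least $x/(2\sqrt{D_F})$ nonzero $a\in\cO_F$ have all conjugates of modulus
$\le t$. Attach to such an $a$ the integers
$m_v=\lfloor\log(t/|a|_v)\rfloor\ge0$, for $v$ archimedean. Their sum is at
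most $\log x$, so there are at most
$x^{1/10}(1-e^{-1/10})^{-n}\le11^nx^{1/10}$ possible vectors $(m_v)$. Two
generators of one ideal with the same vector differ by a unit whose conjugates
have modulus $\le e$. Distinct integers differ by at least $1$ in some
embedding, so by packing there are at most $7^n$ such units. Hence $F$ has at
least $x^{9/10}/(2\cdot77^n\sqrt{D_F})$ ideals of norm $\le x$.

Suppose that all primes of degree one and norm $\le x$ lie in $\Sigma$. Then
the number of these ideals is at most
\[
x^{3/4}\prod_{N\mathfrak p\le x}(1-N\mathfrak p^{-3/4})^{-1}
\le x^{3/4}\,3^{|\Sigma|}\zeta(3/2)^n .
\]
Since $n\le C\log 2D_F$, this forces $\log x\le C(\log 2D_F+|\Sigma|)$.
\end{proof}

\section{Short elements with prescribed local tori}

We keep the lattice $\Gamma$ of \S2. Two maximal $K_v$-tori of $H$ are
\emph{stably conjugate} if an inner automorphism over $\overline K_v$ induces a
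$K_v$-isomorphism between them. For parahoric subgroups we refer to \cite{Ti2}.

\begin{lemma}\label{local}
Let $v$ be a finite place of moderate norm, $T$ a maximal $K_v$-torus of $H$,
and $n$ a moderate integer. Let $U$ and $\widetilde U$ be the stabilizers in
$H(K_v)$ and $\widetilde H(K_v)$ of a point of the building. Then there are
$t_1,\dots,t_n$ in the image of $\widetilde U$, and an open normal subgroup
$U'\subset U$ of moderate index, with the following property. For $i\neq j$,
every $g\in t_i^{-1}t_jU'$ is regular semi-simple, and $T_g$ is stably
conjugate to $T$.
\end{lemma}

\begin{proof}
Put $k=K_v$ and $q=q_v$. Let $\pi$ be a uniformizer, normalize $|\pi|=1/q$, and
extend $|\cdot|$ to $\overline k$. By (\ref{vol}), every nonzero bounded integer
has moderate absolute value. Let $k'$ be the splitting field of $T$. Its degree
is bounded, so its discriminant over $k$ has moderate absolute value by the
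bound for the different \cite[Ch.~III, \S6]{Se}. Let $\Xi\subset X(T)$ consist
of the roots and the nonzero differences of two roots.

\emph{Construction of the $t_i$.} Let $\widetilde T\subset\widetilde H$ be the
preimage of $T$. Fix a cocharacter $\mu$ of $\widetilde T$, depending only on
$\Phi$, with $\langle\chi,\mu\rangle\ne0$ for all $\chi\in\Xi$. For
$\theta\in\cO_{k'}$ and $z\in\pi\cO_k$ put $t(z)=N_{k'/k}(\mu(1+z\theta))$. This
element lies in the maximal compact subgroup of $\widetilde T(k)$, and
\[
\chi(t(z))=\prod_{\sigma\in\Ga(k'/k)}(1+z\,\sigma\theta)^{\langle\chi,\sigma\mu\rangle}
=1+f_\chi(\theta)z+\cdots,\qquad
f_\chi(\theta)=\sum_\sigma\langle\chi,\sigma\mu\rangle\,\sigma\theta ,
\]
is a power series in $z$ with integral coefficients.

Apply Cramer's rule to the matrix $(\sigma\theta_j)$, where $(\theta_j)$ is an
$\cO_k$-basis of $\cO_{k'}$. It gives a moderate $\delta$ with
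$\max_j|f_\chi(\theta_j)|\ge\delta$ for all $\chi\in\Xi$. Fix a bounded $a$ with
$2^a\ge|\Xi|$ and put $\delta_1=\delta q^{-a}$. Each subgroup
$\{\theta:|f_\chi(\theta)|<\delta_1\}$ has index $>q^a$ in $\cO_{k'}$. So we can
choose $\theta$ outside all of them. Then for $|z|,|z'|<\delta_1$ and
$\chi\in\Xi$,
\[
|\chi(t(z))-\chi(t(z'))|=|f_\chi(\theta)|\,|z-z'|\ge\delta_1|z-z'|.
\]
Choose $nq^{2\dim G}$ points $z$ with $|z|<\delta_1$ and moderate mutual
distances.

The elements $t(z)$ lie in a common parahoric subgroup $P$. Iwahori subgroups
are conjugate, so after conjugating $T$ we may assume that $P$ and
$\widetilde U$ contain a common Iwahori subgroup $I$. The index $[P:I]$ is at
most the order of the finite reductive quotient of $P$, hence at most
$q^{2\dim G}$. So $n$ of the $t(z)$ lie in one left coset of $I$. Multiply them
by the inverse of the first one and project to $H$. We get
$t_1,\dots,t_n\in T(k)$ in the image of $\widetilde U$, and a moderate
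$\varepsilon<1$, such that
\begin{equation}\label{sep}
|\chi(t_i^{-1}t_j)-1|>\varepsilon\qquad(i\ne j,\ \chi\in\Xi).
\end{equation}

\emph{Construction of $U'$.} Let $\alpha_1,\dots,\alpha_r$ be simple roots. For
$s\in T$ put
\[
R(y;s)=\prod_{w\in W}\Big(y_0-\sum_{i=1}^r y_i\,\alpha_i(ws)\Big).
\]
The coefficients of this polynomial in $y$ lie in $\Z[X(T)]^W$. So they are
integral combinations of the characters of finitely many irreducible
representations of $H$ over $k'$, and this list depends only on $\Phi$. Choose
a $U$-stable $\cO_{k'}$-lattice in each of these representations. Let $m$ be
minimal with $q^{-m}<\varepsilon^{|W|}$, and let $U'$ be the kernel of the
action of $U$ on these lattices modulo $\pi^m$. Its index is at most $q^{Cm}$,
which is moderate.

Let $t=t_i^{-1}t_j$ and $g\in tU'$. Let $s\in T(\overline k)$ be conjugate to
the semi-simple part of $g$. Then $R(y;s)\equiv R(y;t)\pmod{\pi^m}$. Substitute
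$y_0=\sum y_i\alpha_i(t)$, which annihilates $R(y;t)$. Gauss's lemma gives
\[
\prod_{w\in W}\max_i|\alpha_i(t)-\alpha_i(ws)|\le q^{-m}<\varepsilon^{|W|}.
\]
The $\alpha_i$ generate $X(T)$ and the $\alpha_i(t)$ are units. So after
replacing $s$ by a suitable $ws$, we have $|\chi(s)-\chi(t)|<\varepsilon$ for
all $\chi\in X(T)$. By (\ref{sep}), $s$ is regular. Hence $g$ is semi-simple,
and $s=xgx^{-1}$ for some $x\in H(\overline k)$.

For $\sigma\in\Ga(\overline k/k)$, the element $n_\sigma=\sigma(x)x^{-1}$
conjugates $s$ to $\sigma(s)\in T$, so it normalizes $T$. Since $\sigma(t)=t$,
we also have $|\chi(\sigma s)-\chi(t)|<\varepsilon$ for all $\chi$. Thus for a
root $\alpha$, the root $\alpha'=\alpha\circ\mathrm{Int}\,n_\sigma$ satisfies
$|\alpha'(t)-\alpha(t)|<\varepsilon$. By (\ref{sep}), $\alpha'=\alpha$. Therefore
$n_\sigma\in T$, and $\mathrm{Int}\,x\colon T_g\to T$ is defined over $k$.
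\end{proof}

\begin{prop}\label{coset}
Let $S$ be a nonempty set of boundedly many finite places of moderate norm, and
let $T_v$ be a maximal $K_v$-torus of $H$ for each $v\in S$. There is a subset
$\Omega\subset\Gamma$ such that:
\begin{enumerate}
\item[(a)] every $\gamma\in\Omega$ is regular semi-simple and $\R$-regular, and
$T_\gamma$ is stably conjugate to $T_v$ for all $v\in S$;
\item[(b)] some $\gamma\in\Omega$ has $\lambda(\gamma)\le C\log V$;
\item[(c)] if $l\ge2$, then for every integer $N\ge V$ the function $\lambda$
takes at least $N$ distinct values $\le C\log N$ on $\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
The group $\Gamma$ is relatively compact in the finite adelic group of $H$. For
$v\in S$, let $U_v$ be the stabilizer of a $\Gamma$-fixed point in the building.
Let $U^S\supset\Gamma$ be a compact open subgroup of the finite adelic group
away from $S$. Put
\[
\Lambda=H(K)\cap\cG\cap\Big(U^S\times\prod_{v\in S}U_v\Big).
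\]
After a conjugation in $\cG$, the lattice $\Lambda$ is in good position. The
integer $n=[\Lambda:\Gamma]+1$ is at most $CV$. Lemma \ref{local} provides
$t_{j,v}$ and $U'_v$ for this $n$. The subgroup
$\Lambda'=\Lambda\cap\prod_{v\in S} U_v'$ is normal in $\Lambda$, expanding, and
of moderate covolume.

The group $\widetilde H(\F)$ is connected and noncompact. By strong
approximation there are $g_1,\dots,g_n\in\Lambda$ with $g_j\in t_{j,v}U'_v$ for
all $v\in S$. By Lemma \ref{short}, we may change $g_j$ within $\Lambda'g_j$ so
that $d(o,g_jo)\le C\log V$. Two of the $g_j$ lie in the same left coset of
$\Gamma$. This gives $\gamma_0=g_i^{-1}g_j\in\Gamma$ with $i\ne j$ and
$\lambda(\gamma_0)\le C\log V$. Put $\Gamma'=\Gamma\cap\Lambda'$. The coset
$\Gamma'\gamma_0$ lies in $t_{i,v}^{-1}t_{j,v}U'_v$ for each $v\in S$. So the set
$\Omega$ of its $\R$-regular elements satisfies (a). If $l=1$, then
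$\gamma_0\in\Omega$ and we are done.

Let $l\ge2$. Then $\Gamma'$ is expanding, of moderate covolume. Fix a unit
vector $Y$ in the open Weyl chamber. We claim that for $s\ge C$ and
$\eta\le c$,
\begin{equation}\label{close}
\ell(g)=sY+O(\eta)\qquad\text{for all } g\in B_\eta\exp(sY)B_\eta .
\end{equation}
Let $\mathfrak n_j$ be the nilradical of the $j$-th maximal standard parabolic
subalgebra of $\mathrm{Lie}\,\cG$. The representation
$\bigwedge^{\dim\mathfrak n_j}\mathrm{Lie}\,\cG$ has a highest restricted weight
$\varpi_j$ of multiplicity one, and the $\varpi_j$ are linearly independent. In
a weight basis, $e^{-s\varpi_j(Y)}\exp(sY)$ is diagonal, with one entry $1$ and
the others in $(0,1/2]$. By Gershgorin's theorem, its product with a matrix
$1+O(\eta)$ has spectral radius $1+O(\eta)$. The spectral radius of $g$ is
$e^{\varpi_j(\ell(g))}$, so (\ref{close}) follows.

Now apply Lemma \ref{short} to the coset $\Gamma'\gamma_0$, with $\eta=c/N$ and
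$a=\exp(sY)$, where $s=C\log N+j/N$ for $j=1,\dots,N$. For small $c$,
(\ref{close}) shows that the $N$ resulting elements are $\R$-regular and have
distinct lengths. This proves (c), and hence (b).
\end{proof}

\section{Proof of Theorem A}

Let $\Gamma_1,\Gamma_2$ have covolume at most $V$. Put
$\vartheta_i=\sum_{v\nmid\infty}|\Delta_i\setminus\Delta_i^v|$. This sum is
finite and is unchanged by complex conjugation. Number the lattices so that
$([K_1:\Q],\vartheta_1)\le([K_2:\Q],\vartheta_2)$ lexicographically. Theorem
\ref{A} follows from Proposition \ref{coset}(b) and the next statement.

\begin{thm}\label{witness}
Suppose that $\Gamma_1,\Gamma_2$ do not have the same local type. Then there is
a set $\Omega\subset\Gamma_1$ as in Proposition \ref{coset} such that
\[
\nu(\chi(\gamma))\notin\nu(E(\gamma'))
\]
for all $\gamma\in\Omega$, all nonzero $\chi\in X(T_\gamma)$ and all semi-simple
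$\gamma'\in\Gamma_2$.
\end{thm}

\begin{proof}
\emph{Step 1: an auxiliary field.} Consider the list $\Gamma_1,\Gamma_2$ if
$\F=\R$, and the list $\Gamma_1,\Gamma_1^c,\Gamma_2,\Gamma_2^c$ if $\F=\C$. For
the trace field $k$ of a member, put $n(k)=[K_1k:K_1]$. Let
$\psi(b)=6(\omega b)^4$. One of the four numbers
$b=1,\psi(1),\psi^2(1),\psi^3(1)$ has the property that no $n(k)$ lies in
$(b,\psi(b)]$; fix such a $b$. Call a member \emph{near} if $n(k)\le b$, and
\emph{far} otherwise.

Let $F$ be the compositum of the fields $L$ of the near members. It has bounded
degree over $K_1$. By our numbering it then has bounded degree over each of
these fields $L$. The different of a compositum divides the product of the
differents, so $D_F$ is moderate by (\ref{vol}).

We are in \emph{Case I} if $\F=\C$ and $\Gamma_1^c$ is near, and in \emph{Case
II} otherwise. In Case II with $\F=\C$, at most one of $\Gamma_2,\Gamma_2^c$ is
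near. Indeed, if both were, then
$[K_1^cK_2^c:K_2^c]=[K_1K_2:K_2]\le n(K_2)\le b$. This would give
$n(K_1^c)\le b\cdot n(K_2^c)\le b^2\le\psi(b)$, so that $\Gamma_1^c$ would be
near.

\emph{Step 2: choice of places.} Consider the pairs $(\Gamma',\varphi)$, where
$\Gamma'$ is $\Gamma_2$ or (if $\F=\C$) $\Gamma_2^c$, its trace field is $K_1$,
and $\varphi\colon\Delta_1\to\Delta'$ is a Galois-equivariant isomorphism. There
are at most $12$ pairs. Whenever some finite place $v$ has
$\varphi(\Delta_1^v)\not\subset\Delta'^{\,v}$, put one such $v$ into $S$. Let
$T_v$ contain a maximal split torus of $H_1$ over the completion at $v$. Since
$v\in\Ram(H')$, its norm is moderate.

Let $\mathcal W=W\times W$ in Case I and $\mathcal W=W$ in Case II. For each
conjugacy class of $\mathcal W$ in turn, choose a prime $\mathfrak p$ of $F$ with
$F_{\mathfrak p}=\Q_p$. The embedding $\iota\colon F\to\Q_p$ defines a place $v$
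of $K_1$. In Case I, its composite with complex conjugation defines a second
place $v'\neq v$. We require these places to lie outside $\Ram(H_1)$ and to
differ from those already chosen. Together with the primes ramified over $\Q$,
this excludes $O(\log V)$ primes of $F$. So by Lemma \ref{prime} we can take $p$
moderate.

The group $H_1$ is quasi-split and of inner type at $v$ and $v'$, hence split.
By Lang's theorem and lifting, each class of $W$ is the Frobenius class of an
unramified maximal torus of a split $p$-adic group. Add $v$ (and $v'$) to $S$,
with tori realizing the given class of $\mathcal W$.

Let $\Omega$ be given by Proposition \ref{coset}. Take $\gamma\in\Omega$ and put
$T=T_\gamma$. The group $\Ga_F$ acts on $X(T)$, and in Case I also on $X(T^c)$,
through the Weyl groups \cite[Lemma 4.1]{PR}. Its image in $\mathcal W$ meets
every conjugacy class. By Jordan's theorem the image is all of $\mathcal W$.

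Now suppose that $\nu(a_1)=\nu(a_2)$, where $a_1=\chi(\gamma)$ with $\chi\ne0$,
and $a_2\in E(\gamma')$. We will show that the lattices have the same local type.

\emph{Step 3: removing the far factors.} The relation says that a product of two
or four units equals $1$. There is one unit for each member of the list, lying in
the eigenvalue group of an element of that member. Let $x$ be the product of the
near factors. We claim that $x$ is a root of unity.

The compositum $F'$ of the splitting fields of the corresponding tori contains
$x$, and $[F':K_1]\le(\omega b)^4$. Suppose that $|\tau x|\neq1$ for some
$\tau\in\Ga_\Q$. Then for every $\sigma\in\Ga_{F'}$, some far factor $y$ has
$|\tau\sigma y|\ne1$. If $k$ is the trace field belonging to $y$, then
(\ref{unit}) confines $\sigma$ to at most two cosets of $\Ga_{F'k}$. This
subgroup has index at least $n(k)/[F':K_1]>6$ in $\Ga_{F'}$. There are at most
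three far factors, and six such cosets cannot cover $\Ga_{F'}$. So all conjugates
of $x$ have modulus $1$, and Kronecker's theorem proves the claim.

\emph{Step 4: the trace fields.} We work in $\overline\Q^\times\otimes\Q$. Put
$\cE_1=E(\gamma)\otimes\Q$ and $\cE_2=E(\gamma')\otimes\Q$; both have dimension
at most $r$. As $W$ acts irreducibly on $X(T)\otimes\Q$ and $\gamma$ has infinite
order, evaluation at $\gamma$ is an isomorphism $X(T)\otimes\Q\to\cE_1$. In
particular, $a_1$ is nonzero in $\cE_1$. The spaces $\cE_2$ and $\cE_2^c$ are
$\Ga_F$-stable when the corresponding lattices are near.

In Case II, Steps 1 and 3 show that $a_1$ lies in $\cE_2$ or in $\cE_2^c$,
belonging to a near lattice. By irreducibility and dimension, $\cE_1$ equals that
space.

In Case I, $\cE_1$ and $\cE_1^c$ are nonisomorphic irreducible $\Ga_F$-modules,
so $a_1a_1^c$ generates their direct sum. By Step 3 this sum lies in the sum of
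the near ones among $\cE_2,\cE_2^c$. By dimension, both are near and
$\cE_1\oplus\cE_1^c=\cE_2\oplus\cE_2^c$. Hence $\cE_1$ is $\cE_2$ or $\cE_2^c$.

So in both cases, after conjugating $\Gamma_2$ if necessary, $\Gamma_2$ is near
and $\cE_1=\cE_2$. Let $\sigma\in\Ga_{K_1}$. Then $\sigma\cE_2=\cE_1$ contains an
element of modulus $\ne1$. By (\ref{unit}), $\sigma|_{K_2}$ is the identity or
complex conjugation. Suppose that $\F=\C$ and the latter holds. Then
$\cE_1^c=\cE_2^c=\sigma\cE_2=\cE_1$, which is impossible in Case I. Also
$n(K_2^c)=n(\sigma K_2)=n(K_2)$, which is impossible in Case II. Therefore
$K_2\subset K_1$, and our numbering gives $K_1=K_2=:K$.

\emph{Step 5: the Tits indices.} Let $T'$ be a maximal $K$-torus of $H_2$
containing $\gamma'$. By dimension, $X(T')\otimes\Q\to\cE_2$ is an isomorphism.
So we get a $\Ga_K$-isomorphism $f\colon X(T)\otimes\Q\to X(T')\otimes\Q$. The
group $\Ga_F$ acts on the first space through the whole Weyl group. Since
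$L_2\subset F$, it acts on the second through a subgroup of the Weyl group. Thus
$f$ identifies the two Weyl groups.

We claim that there is a Galois-equivariant isomorphism
$\varphi\colon\Delta_1\to\Delta_2$ such that
\begin{equation}\label{incl}
\varphi(\Delta_1^v)\subset\Delta_2^v\quad\text{whenever $T$ contains a maximal
$K_v$-split torus of $H_1$.}
\end{equation}
Suppose that the type is not $B_2$, $F_4$ or $G_2$. By \cite[Lemma 4.4]{PR}, a
rational multiple of $f$ is an isomorphism of root systems, and it induces an
equivariant $\varphi$. A $K_v$-cocharacter of $T$ defining a minimal parabolic
subgroup corresponds to a $K_v$-cocharacter of $T'$. The latter defines a
parabolic $K_v$-subgroup of $H_2$ of the corresponding type, which gives
(\ref{incl}). In the three remaining types $\varphi$ is unique, and the possible
sets $\Delta^v$ are totally ordered by inclusion, according to the rank. Then
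(\ref{incl}) follows from
$\mathrm{rk}_{K_v}H_1=\mathrm{rk}_{K_v}T=\mathrm{rk}_{K_v}T'\le\mathrm{rk}_{K_v}H_2$.

If the inclusion $\varphi(\Delta_1^v)\subset\Delta_2^v$ failed at some finite
place, it would fail at one chosen in Step 2, contradicting (\ref{incl}). So it
holds at all finite places. As $\vartheta_1\le\vartheta_2$, it is an equality at
all of them. At the place with completion $\F$, (\ref{incl}) applies because
$\gamma$ is $\R$-regular. Equality holds there since both groups are isomorphic
to $G$. At the other archimedean places both sets are empty. So the lattices have
the same local type, a contradiction.
\end{proof}

\section{Proof of Theorem B}

Let $K$ and $\varphi$ be as in Definition 2.

(i) By \cite[Proposition 7.1]{PR}, a $*$-orbit is distinguished over $K$ if and
only if it is distinguished over every $K_v$. So $\varphi$ matches the Tits
indices over $K$. The space $M_i$ is compact exactly when $H_i$ is
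$K$-anisotropic. Finally, $H_2$ is an inner twist of $H_1$ that is quasi-split at
the finite places outside $\Ram(H_1)$. There are finitely many such groups, by
the proof of \cite[Theorem D]{PR}.

(ii) The isomorphisms $H_1\to H_2$ inducing $\varphi$ form a $K$-torsor under the
adjoint group $H_1$. A $K$-point of this torsor gives an isometry of $\fX$ that
makes the lattices commensurable. By the Hasse principle
\cite[Theorem 6.22]{PlR}, it suffices to find a point over each $K_v$.

Minimal parabolic $K_v$-subgroups of $H_1$ and $H_2$ have types that correspond
under $\varphi$. Let $Z_1,Z_2$ be Levi factors of them. Then the torsor reduces
to $Z_1$. The centre of $Z_1$ is a quasi-trivial torus, since the distinguished
simple roots form a basis of its character group. So we need only a
$K_v$-isomorphism between the adjoint groups of $Z_1$ and $Z_2$ that induces
$\varphi$. These groups are anisotropic. If $v$ is archimedean they are compact,
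and every isomorphism of their diagrams is realized. If $v$ is finite, the tables
in \cite{Ti} show that in the non-exceptional types they are products of Weil
restrictions of groups $\mathrm{PGL}_{1,D}$, with $D$ a quaternion division
algebra. Such an algebra over a local field is unique. So again every
Galois-equivariant isomorphism of diagrams is realized.

(iii) We argue as in \cite[\S9]{PR}. Let $\gamma\in\Gamma_1$ lie in a maximal
$K$-torus $T$. Consider the variety $Y$ of those embeddings $T\to H_2$ that
extend to isomorphisms inducing $\varphi$. It is a homogeneous space of
$\widetilde H_2$ with stabilizer $\widetilde T$.

Over $K_v$, the torus $T$ is elliptic in a Levi subgroup of $H_1$. Since
$\varphi(\Delta_1^v)=\Delta_2^v$, an inner twist of this subgroup is the
corresponding Levi subgroup of $H_2$. Elliptic maximal tori over a local field
transfer to all inner twists \cite[\S10]{Ko}, so $Y(K_v)\ne\emptyset$. The
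hypothesis on $K$ provides a real place where $\widetilde T$ is anisotropic.
Hence $H^2(K,\widetilde T)\to\prod_vH^2(K_v,\widetilde T)$ is injective
\cite[Proposition 6.12]{PlR}. Under this condition $Y$ satisfies the Hasse
principle \cite[Theorem 7.3]{Bo}, so $Y(K)\ne\emptyset$.

The image of $\gamma$ under a $K$-point of $Y$ has the same eigenvalues as
$\gamma$, hence the same translation length, and a power of it lies in
$\Gamma_2$. By symmetry, $\Q\cdot L(M_1)=\Q\cdot L(M_2)$. \qed

\section{Lengths of closed geodesics}

Consider the set
\[
Z=\{(x,y)\in\R_{>0}^l\times\R_{>0}^l: Q(\log x)=Q(\log y)\},
\]
which is definable in $\R_{\exp}$. Let $Z^{\rm alg}$ be the union of its
connected semialgebraic subsets of positive dimension. By
\cite[Corollary 1]{BNZ}, there is a polynomial $P$ with the following property.
At most $P(g,h)$ points of $Z\setminus Z^{\rm alg}$ generate a field of degree
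$\le g$ and have logarithmic height $\le h$.

\begin{lemma}\label{alg}
If $(x,y)\in Z^{\rm alg}$, then $a\cdot\log x=b\cdot\log y$ for some
$a,b\in\Q^l$ with $a\ne0$.
\end{lemma}

\begin{proof}
There is a continuous semialgebraic path $(x(t),y(t))$ in $Z$ that starts at
$(x,y)$ and is analytic and nonconstant for $0<t<1$. Let $z_1,\dots,z_m$ be a
maximal subset of the coordinates of $(\log x(t),\log y(t))$ that is
$\Q$-linearly independent modulo constants. Then $m\ge1$. The path of logarithms
lies in $(\log x,\log y)+\mathcal Y$, where $\mathcal Y$ is a rational subspace
on which the $z_j$ are coordinates.

By Ax's theorem \cite{Ax}, the field $\C(z_1,\dots,z_m,e^{z_1},\dots,e^{z_m})$
has transcendence degree at least $m+1$ over $\C$. The $e^{z_j}$ are algebraic
over $\C(t)$, so the $z_j$ are algebraically independent. Hence the equation of
$Z$ holds on the whole affine space. For a nonzero rational vector
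$(p,p')\in\mathcal Y$ we get $Q(\log x+sp)=Q(\log y+sp')$ for all $s$. The
quadratic terms give $Q(p)=Q(p')$, so $p\ne0$. The linear terms give the required
relation.
\end{proof}

\noindent{\bf Proof of Theorem C.} Suppose that the local types differ, and take
$\Omega\subset\Gamma_1$ from Theorem \ref{witness}. Let $\gamma\in\Omega$ and let
$\gamma'\in\Gamma_2$ be semi-simple. Then
\begin{equation}\label{norel}
a\cdot u(\gamma)\neq b\cdot u(\gamma')\qquad
\text{for all } a,b\in\Q^l \text{ with } a\ne0 .
\end{equation}
Otherwise we could clear denominators and exponentiate, and by (\ref{indep}) this
would contradict Theorem \ref{witness}.

If $l=1$, (\ref{norel}) says that $\lambda(\gamma)\notin\Q\cdot L(M_2)$, and
Proposition \ref{coset}(b) finishes the proof. Under Schanuel's conjecture the
same holds for all $l$, as in \cite[Proposition 8.6]{PR}. Indeed, the
$u_j(\gamma)$ and $u_j(\gamma')$ are logarithms of algebraic numbers. So
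(\ref{norel}) makes the $u_j(\gamma)$ algebraically independent over
$\Q(u(\gamma'))$, and $Q(u(\gamma))$ is not a rational multiple of
$Q(u(\gamma'))$.

It remains to prove the first assertion for $l\ge2$. Let $N=\lceil V^B\rceil$,
with $B\ge1$ to be chosen. Take $N$ elements $\gamma\in\Omega$ with distinct
lengths $\le C\log N$. Suppose that for each of them there are $m\le V^A$ and
$\gamma'\in\Gamma_2$ with $m\lambda(\gamma)=\lambda(\gamma')$. The points
$(e^{mu(\gamma)},e^{u(\gamma')})$ then lie in $Z$. By (\ref{norel}) and Lemma
\ref{alg}, they lie outside $Z^{\rm alg}$.

Such a point determines $m\lambda(\gamma)$, so there are at least $NV^{-A}$ of
them. By (\ref{vol}) and (\ref{ht}), each generates a field of degree at most
$C(\log V)^4$ and has height at most $CV^A\log N$. Therefore
\[
V^{B-A}\le P\big(C(\log V)^4,\;CV^A\log N\big)\le V^{C'}B^{C'},
\]
where $C'$ depends only on $\fX$ and $A$. Since $V\ge2$, this is false for a
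suitable $B=B(\fX,A)$. So some length of $M_1$ that is at most $CB\log V$
violates the hypothesis. The statement on commensurability follows from Theorem
\ref{B}(ii). \qed

\medskip
The sharpness comes from the familiar growth of systoles in congruence covers,
which goes back to Buser and Sarnak \cite{BS}.

\begin{prop}\label{sharp}
For every $\fX$ there are $c>0$ and, for arbitrarily large $V$, lattices
$\Gamma_1,\Gamma_2$ of covolume at most $V$ with nonisomorphic trace fields, such
that neither $M_1$ nor $M_2$ has a closed geodesic of length $\le c\log V$. In
particular, Theorems \ref{A} and \ref{C} fail with $C=c$.
\end{prop}

\begin{proof}
Fix two lattices with nonisomorphic trace fields; they exist by \cite{BH}. For
each, choose an invariant $\cO_{K_i}$-lattice in the Lie algebra of $H_i$. Let
$\Gamma_i$ be the subgroup acting trivially on it modulo $m\ge3$. The covolumes
are at most $V=m^C$. If $\gamma\in\Gamma_i$ is semi-simple and nontrivial, it has
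an eigenvalue $a\ne1$, and $(a-1)/m$ is an algebraic integer. So a conjugate of
$a$ has modulus at least $m-1$. By (\ref{unit}), this conjugate or its complex
conjugate is an eigenvalue of $\mathrm{Ad}\,\gamma$. Hence
$\lambda(\gamma)\ge c\log m$.
\end{proof}

\section{Finitely many Laplace eigenvalues}

We prove Theorem \ref{D}. Suppose that the local types differ. Let $e=1$ if
$\F=\R$ and $e=3$ if $\F=\C$, and put $d_i=[K_i:\Q]$. By \S6, after passing to a
power, there is $\gamma\in\Gamma_1$ whose length $\lambda$ satisfies
$1\le\lambda\le C\log V$ and $\lambda\notin L(M_2)$.

\medskip
\noindent{\bf Separation of lengths.} Let $\gamma'\in\Gamma_2$ have length at
most $\lambda+1$. The distinct numbers $x=\exp u(\gamma)$ and $x'=\exp u(\gamma')$
generate a field of degree $D\le Cd_1d_2$ if $\F=\R$, and $D\le C(d_1d_2)^2$ if
$\F=\C$. Liouville's inequality, (\ref{vol}) and (\ref{ht}) give
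\[
-\log|x-x'|\le D\,\big(h(x)+h(x')+\log2\big)\le Cd^e\log V .
\]
So $\lambda$ is at distance at least $\delta_0=V^{-Cd^e}$ from $L(M_2)$.
Comparing with $x'=1$ in the same way, we may assume that both systoles are at
least $\delta_0$.

\medskip
\noindent{\bf The trace formula.} Let $n=\dim\fX$. Write the eigenvalues of a
compact quotient $M$ as $\rho^2+\xi_j^2$, where $\rho^2$ is the bottom of the
spectrum of $\fX$. For even $g\in C_c^\infty(\R)$, the Selberg trace formula
\cite{Ga} reads
\[
\sum_j\widehat g(\xi_j)=\mathrm{vol}(M)\int\widehat g(\xi)\,p(\xi)\,d\xi
+\sum_{[\gamma]\ne1}w(\gamma)\,g(\lambda(\gamma)).
\]
Here $w(\gamma)\ge c\,\lambda(\gamma_*)e^{-C\lambda(\gamma)}>0$, where $\gamma_*$
is the primitive element under $\gamma$. The Plancherel density $p$ is a smooth
symbol of order $n-1$, so its Fourier transform is a bounded function on
$|t|\ge1/2$.

Apply the formula to a nonnegative positive definite function supported in
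$[-1/\xi,1/\xi]$, where $\xi>1/\delta_0$. It shows that each $M_i$ has at most
$CV\xi^n$ eigenvalues $\le\rho^2+\xi^2$.

Next fix an even $\phi\ge0$ supported in $[-1,1]$, with $\phi(0)=1$. For
$\delta<\delta_0/2$ take $g(t)=\phi((t-\lambda)/\delta)+\phi((t+\lambda)/\delta)$.
The geodesic sum vanishes for $M_2$, and is at least $w_0=\delta_0V^{-C}$ for
$M_1$. The volume terms are $O(V\delta)$. For real $\xi$ we have
$|\widehat g(\xi)|\le C\delta(\delta\xi)^{-2n}$. So by the eigenvalue count, the
terms with $\xi_j>\delta^{-2}$ contribute $O(V\delta)$. If
$J\ge CV\delta^{-2n}$, all terms with $j>J$ are of this kind.

As a function of the eigenvalue $\rho^2+\xi^2\ge0$, the quantity
$\widehat g(\xi)$ is Lipschitz with constant at most $V^C$. Under the hypothesis
of the theorem, the terms with $j\le J$ for the two manifolds thus differ by at
most $V^C/J$ in total. Subtracting the two trace formulas gives
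\[
w_0\le CV\delta+V^C/J .
\]
This is false for $\delta=cw_0/V$ with $c$ small and $J=V^{Cd^e}$ with $C$ large.
\qed

\end{document}
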